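\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cV{{\mathcal V}}
\def\tS{{\tilde\Sigma}}
\def\tg{{\tilde\gamma}}
\def\curl{\operatorname{curl}}

\title[Exponential growth for periodic Euler flows]{Exponential growth
of the vorticity gradient for an open set of periodic Euler flows.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
An ideal incompressible fluid moves, without forcing, through a doubly
periodic array of fixed obstacles in the plane. We find a solution with
a neighborhood in which an open and dense set of smooth initial data
leads to exponential growth of the vorticity gradient, for all large
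times. No symmetry of the data is assumed. The growth takes place in
$L^1$ and away from the boundary. The same neighborhood contains vortex
patches whose perimeter grows exponentially.
\end{abstract}
\maketitle

\section{Introduction.}

Our subject is the creation of small scales by the two-dimensional
Euler equation. The vorticity $\omega$ is carried by the flow, so it
remains bounded, while its gradient can grow at most double
exponentially. Yudovich \cite{Yu2} conjectured that unbounded growth
occurs for a substantial set of flows. Fast growth is known for special
solutions. Kiselev and \v Sver\'ak \cite{KS} obtained the double
exponential rate at the boundary of a disc, and Zlato\v s \cite{Zl}
obtained an exponential rate on the torus for $C^{1,\alpha}$ vorticity.
Both constructions use an exact odd symmetry, which a general
perturbation destroys.

Much less is known about growth that survives perturbation. Linear
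growth near stable steady states goes back to Nadirashvili \cite{Na}.
It was developed by Drivas, Elgindi and Jeong \cite{DEJ}, who also found
patches with unbounded perimeter; see \cite{CS} for recent work in the
half-plane. Jeong, Yao and Zhou \cite{JYZ} proved superlinear growth
for an open set of data on the torus. Alazard and Said \cite{AS} proved
loss of regularity in infinite time for a residual set of data. We
refer to \cite{DE} for a survey. To our knowledge it has remained open,
in every fixed domain, whether exponential growth can hold on an open
set of smooth data, and whether the perimeter of a patch can grow
exponentially for all time. Exponential growth for generic vorticity
was obtained by Boyland \cite{Bo} for a fluid stirred from outside by
moving rods. We answer both questions for the unforced equation in a
class of periodic domains.

Let $D$ be an obstacle, for instance a closed disc of radius less than
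$1/2$ centered at the origin. The fluid fills the closure $\tS$ of
$\R^2\setminus(D+\Z^2)$, and obeys
\begin{equation}\label{E}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad {\rm div}\,u=0,\qquad
u\cdot n=0\ \text{ on }\partial\tS .
\end{equation}
The velocity and the pressure are periodic with respect to
$\cL=2\Z^2$. Thus (\ref{E}) is an equation on $\Sigma=\tS/\cL$, which
is the flat torus $\T=\R^2/\cL$ with four holes. We write
$\omega=\curl u$, and denote by $\varphi_{s,t}$ the flow map from time
$s$ to time $t$, both on $\Sigma$ and on $\tS$. Put
\[
d(u,u')=\|u-u'\|_{L^2(\Sigma)}+\|\curl u-\curl u'\|_{L^4(\Sigma)} .
\]

\begin{theorem}{\rm (The Growth Theorem)}\label{t1}
Let $D$ satisfy conditions (A) and (B) of Section \ref{asm}. There are
a smooth time-periodic solution $u_*$, a compact set $K$ in the
interior of $\Sigma$, and numbers $\delta,\lambda>0$ with the following
property. If $u$ is a smooth solution and $d(u(0),u_*(0))<\delta$, then
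either
\begin{equation}\label{grow}
\|\nabla\omega(t)\|_{L^1(K)}\geq e^{\lambda t}
\quad\text{for all sufficiently large }t,
\end{equation}
or some level set of $\omega(0)$ has infinite length in $K$ and meets
every closed curve in $\Sigma$ that is not contractible in $\T$.
\end{theorem}

Here the length of a set is its one-dimensional Hausdorff measure. The
second alternative is impossible if $\omega(0)$ is real analytic and
nonconstant, or if its critical points in $K$ are nondegenerate. The
latter condition is open and dense in the $C^\infty$ topology. So
(\ref{grow}) holds for an open and dense set of smooth data in the
$\delta$-neighborhood of $u_*(0)$.

The next theorem describes material curves, and needs no smoothness.

\begin{theorem}\label{t2}
Let $u$ be a solution with bounded vorticity such that
$d(u(0),u_*(0))<\delta$. Let $\gamma$ be a closed curve in $\Sigma$
that is not contractible in $\T$, and let $\gamma_0\subset\tS$ be one
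period of its lift.

(a) The length of $\varphi_{0,t}(\gamma)$ is at least $e^{\lambda t}$
for all large $t$. There is also a smooth arc $\gamma^u$ in the
interior of $\Sigma$, independent of $u$, such that the same bound
holds for all paths uniformly close enough to $\gamma^u$.

(b) There is $C$ such that, for large $t$, every point of the disc
$\{|x|\leq\lambda t\}$ is within distance $C$ of
$\varphi_{0,t}(\gamma_0)$.

(c) For each bounded $X\subset\tS$ there is $C$ such that, for all
$t\ge0$, the set $\varphi_{0,t}(X)$ is within distance $C$ of the
convex hull of $\varphi_{0,t}(\gamma_0)$.
\end{theorem}

The vorticity of $u_*$ is a constant $c$. A patch $c+\mathbf 1_A$ of
small area is therefore an admissible initial vorticity. If $A$ is a
thin smooth disc whose boundary runs along $\gamma^u$, or a thin
annulus along $\gamma$, its perimeter grows exponentially by (a).

We make no claim about the torus without obstacles, the whole plane, or
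bounded planar domains. The proof needs both a handle and a boundary.
Together they allow a nonzero constant vorticity, and such a vorticity
makes the mean flux through the array rotate. The coupling of vorticity
and harmonic fields behind this effect is known \cite{GGK,Yin}. In
Section \ref{st} we show that the conservation laws keep the rotation
going forever, for all nearby solutions.

The resulting control of the velocity is only in $C^0$, so the rest of
the argument must be topological. The fences used for
Theorem \ref{t2}(c) come from the work of
Dolgopyat, Kaloshin and Koralov \cite{DKK} on periodic stochastic
flows. They show that the spreading of a curve does not depend on the
curve, by building fences out of its lattice translates and of stable
manifolds, which reach far at the initial time and are short later. We
have neither randomness nor stable manifolds for the true flow. We
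replace the latter by preimages of short continua, which we call
pickets. Pickets cut across every curve that winds around the torus,
and a function with level sets of finite length cannot be constant on
pickets of all orders. This frees our estimates from the choice of the
initial data.

Section \ref{geo} constructs the pickets and the fences. It uses
Melnikov's method, applied to cellular flows as in \cite{Be,CW}, and
the persistence of topological crossings \cite{BW,KY}. The exponential
bounds are proved in Section \ref{lb}, and the statements on spreading
in Section \ref{dis}.

\section{Assumptions and standard facts.}\label{asm}

We require the following of the obstacle.

(A) ({\it regularity}) $D$ is the closed region bounded by a smooth
simple closed curve, and $D\subset(-\frac12,\frac12)^2$.

(B) ({\it symmetry}) $D$ is invariant under the reflections in both
coordinate axes.

Condition (B) is used only in Subsection \ref{spl}, and small
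deviations from it do no harm (see Remark \ref{r2}).

Let $J$ be the rotation by $\pi/2$, so that $Ja\cdot b=\det(a,b)$ and
$\curl J\nabla\psi=\Delta\psi$. A vector field on $\Sigma$ is called
{\it admissible} if it is divergence free and tangent to the boundary.
Integrals and inner products are taken over $\Sigma$. Since
$(u\cdot\nabla)u=\frac12\nabla|u|^2+\omega Ju$, equation (\ref{E})
says that $u$ is admissible and
\begin{equation}\label{weak}
\frac d{dt}\langle u,g\rangle=-\int\omega\,Ju\cdot g
\quad\text{for all smooth admissible }g .
\end{equation}

Smooth admissible data give a unique global smooth solution
\cite[Chapter 17]{Ta}, and data with bounded vorticity give a unique
solution in the sense of Yudovich \cite{Yu1}. In both cases we use only
(\ref{weak}) and the following facts. The energy $\|u(t)\|_{L^2}^2$ is
constant. The maps $\varphi_{s,t}$ are area-preserving homeomorphisms
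that preserve each boundary curve and commute with $\cL$. Finally,
$\omega(t,\varphi_{s,t}x)=\omega(s,x)$.

\section{A stable periodic solution.}\label{st}

\subsection{Rotation of the flux.}
An admissible field $u\in L^2$ can be written on $\tS$ as
$u=J\nabla\chi$. The function $\chi$ is constant on each boundary
curve, and $\chi(x)-a\cdot x$ is $\cL$-periodic for a unique vector
$a=a(u)$. The map $u\mapsto a(u)$ is linear and continuous. It is onto
$\R^2$, as one sees by making a linear function constant near each
obstacle. If $g=J\nabla\chi'$ is also admissible, we extend $\chi$ and
$\chi'$ into the obstacles by constants and get
\begin{equation}\label{form}
\int Ju\cdot g=\int_{\T}\det(\nabla\chi,\nabla\chi')
=4\det\big(a(u),a(g)\big).
\end{equation}

Let $\cV$ be the kernel of $a$, and let $\cH$ be its orthogonal
complement among admissible fields. Then $a:\cH\to\R^2$ is an
isomorphism. The elements of $\cH$ have zero curl, and so they are
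smooth up to the boundary. Choose an orthonormal basis
$h_j=J\nabla\chi_j$, $j=1,2$, of $\cH$ such that, with $a_j=a(h_j)$,
\[
\beta=4\det(a_1,a_2)>0 .
\]
Translations by $\Z^2$ preserve $\cH$ and $a$. Hence the $h_j$ are
$\Z^2$-periodic, and
\begin{equation}\label{per}
\chi_j(x+e)-\chi_j(x)=a_j\cdot e,\qquad e\in\Z^2 .
\end{equation}

Write a solution as $u=v+\xi_1h_1+\xi_2h_2$ with $v\in\cV$, and put
$z=\xi_1+i\xi_2$. For any constant $c$, equations (\ref{weak}) and
(\ref{form}) give
\begin{equation}\label{ode}
\dot z=-ic\beta z-\int(\omega-c)\,Ju\cdot(h_1+ih_2).
\end{equation}

Define $\cL$-periodic functions $\psi_0$ and $\psi_1$ by
\[
\Delta\psi_0=0,\quad \psi_0=(-1)^{i+j}\ \text{on }\partial D+(i,j);
\qquad \Delta\psi_1=1,\quad \psi_1=0\ \text{on }\partial\tS .
\]
For $c,\varepsilon>0$ set $v_c=J\nabla(\psi_0+c\psi_1)$,
$\Omega=c\beta$, and
\begin{equation}\label{ustar}
u_*(t)=v_c+\varepsilon\,(h_1\cos\Omega t-h_2\sin\Omega t).
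\end{equation}
This field has vorticity $c$, and its coordinate $z$ is
$\varepsilon e^{-i\Omega t}$. It satisfies (\ref{weak}) for $g\in\cH$
by the computation that gave (\ref{ode}). For $g\in\cV$ both sides of
(\ref{weak}) vanish, by (\ref{form}). So $u_*$ solves (\ref{E}), and
has period $T=2\pi/\Omega$. We denote its flow by $\varphi^*_{s,t}$ and
put $F=\varphi^*_{0,T}$.

\subsection{Stability.}
A nearby solution may drift out of phase with $u_*$, but nothing else
can happen to it.

\begin{proposition}\label{stab}
Fix $c,\varepsilon>0$ and an integer $N\geq1$. There is $C$ such that
the following holds for all small $\delta$. If $u$ is a solution with
bounded vorticity and $d(u(0),u_*(0))<\delta$, then there are times
$0=t_0<t_1<\dots$ with $|t_{n+1}-t_n-NT|\leq C\delta$ such that, for
all $n$ and $t\in[t_n,t_{n+1}]$,
\begin{equation}\label{close}
\|u(t)-u_*(t-t_n)\|_{C^0}\leq C\delta,\qquad
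\|\varphi_{t,t_n}-\varphi^*_{t-t_n,0}\|_{C^0(\tS)}\leq C\delta .
\end{equation}
In particular
$\|\varphi_{t_{n+1},t_n}-F^{-N}\|_{C^0(\tS)}\leq C\delta$.
\end{proposition}

\proof All the bounds below are uniform in $t$. As the vorticity is
carried by an area-preserving flow, $\|\omega(t)-c\|_{L^4}<\delta$.

We first estimate $v$. Let $f_1,\dots,f_4$ be the harmonic functions on
$\Sigma$ equal to $1$ on one boundary curve and to $0$ on the others.
The circulation $\int(\omega f_j+u\cdot J\nabla f_j)$ is conserved,
because its two terms have derivatives $\int\omega u\cdot\nabla f_j$
and $-\int\omega u\cdot\nabla f_j$. Since $J\nabla f_j\in\cV$, it
follows that
\[
\langle v(t)-v_c,J\nabla f_j\rangle=O(\delta).
\]
Write $v(t)-v_c=J\nabla(\psi+f)$, where $\Delta\psi=\omega(t)-c$,
$\psi=0$ on $\partial\Sigma$, and $f$ is in the span of the $f_j$. The
$W^{2,4}$ estimate for the Dirichlet problem gives
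$\|\nabla\psi\|_{C^0}=O(\delta)$. Also
$\langle\nabla\psi,\nabla f_j\rangle=0$, so
$\langle\nabla f,\nabla f_j\rangle=O(\delta)$ for all $j$. As $f$ lies
in a fixed finite-dimensional space, $\|\nabla f\|_{C^0}=O(\delta)$.
Thus $\|v(t)-v_c\|_{C^0}=O(\delta)$.

The energy $\|v\|_{L^2}^2+|z|^2$ is conserved, and so
$|z(t)|=\varepsilon+O(\delta)$. Write $z=|z|e^{-i\theta}$ with
$\theta(0)=O(\delta)$. The integral in (\ref{ode}) is $O(\delta)$,
whence $\dot\theta=\Omega+O(\delta)$. For $n\geq1$ define $t_n$ by
$\theta(t_n)=2\pi Nn$. Then $t_{n+1}-t_n=NT+O(\delta)$, and
$z(t)=\varepsilon e^{-i\Omega(t-t_n)}+O(\delta)$ on $[t_n,t_{n+1}]$.
This gives the first bound in (\ref{close}). The second follows from
Gronwall's inequality, which requires only the Lipschitz constant of
$u_*$. \qed

\section{Geometry of stable curves.}\label{geo}

\subsection{Splitting of the separatrices.}\label{spl}
Let $e_1,e_2$ be the standard basis, and put
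$E=\{\pm2e_1,\pm2e_2\}\subset\cL$.

\begin{proposition}\label{mel}
One can choose $c,\varepsilon>0$ so that $F$ has a hyperbolic fixed
point $q$ in the interior of $\tS$, with positive eigenvalues, such
that $W^s(q)$ and $W^u(q+k)$ have a transverse intersection for every
$k\in E$.
\end{proposition}

We use Melnikov's theorem in the following form (see \cite{Be} and
\cite[Section 4.5]{GH}). Let $X_0$ be a smooth divergence free planar
field with an orbit $x(t)$ going from a hyperbolic saddle $P$ to a
hyperbolic saddle $Q$. Let $X_1(x,t)$ be smooth and periodic in $t$.
For small $\varepsilon>0$ the period map of $X_0+\varepsilon X_1$ has
hyperbolic fixed points $P_\varepsilon$ and $Q_\varepsilon$ near $P$
and $Q$. If
\[
M(s)=\int_\R\det\big(X_0(x(t)),X_1(x(t),t+s)\big)\,dt
\]
has a simple zero, then $W^u(P_\varepsilon)$ and $W^s(Q_\varepsilon)$
have a transverse intersection for all small $\varepsilon>0$.

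\medskip
{\it Proof of Proposition \ref{mel}.}
Consider the grid formed by the lines $x_1\in\frac12+\Z$ and
$x_2\in\frac12+\Z$. By (B) and uniqueness for the Dirichlet problem,
$\psi_0$ is odd under the reflection in each of these lines, and
$\psi_1$ is even. Moreover $\psi_0(x+e_j)=-\psi_0(x)$ and
$\psi_1(x+e_j)=\psi_1(x)$.

By the maximum principle $\psi_0$ has a strict sign in each cell of
the grid. By Hopf's lemma $\nabla\psi_0\neq0$ on the open edges. At a
vertex, the lowest term of the Taylor series of $\psi_0$ is a
homogeneous harmonic polynomial that is odd in both variables and does
not change sign within a quadrant. Hence it is a nonzero multiple of
the product of the two variables. So the vertices are hyperbolic
saddles of $v_0=J\nabla\psi_0$, and the edges are orbits joining them.
At each vertex either both horizontal edges or both vertical edges are
outgoing, and adjacent vertices are of opposite types.

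The gradient of $\psi_1$ vanishes at the vertices, and $\psi_1$ takes
the same value at all of them. For small $c$ the vertices therefore
remain hyperbolic saddles of $v_c$, and they lie on one level of its
stream function. If an edge goes from $P$ to $Q$, the corresponding
unstable separatrix of $P$ for $v_c$ follows this edge into a fixed
small neighborhood of $Q$. Being on the level of $Q$, it is a stable
separatrix of $Q$. Thus the edge persists as an orbit $x_c(t)$ from $P$
to $Q$. Let it cross a fixed transversal at $t=0$. Then
$|\dot x_c(t)|\leq Ce^{-\mu|t|}$, with $C,\mu>0$ independent of small
$c$.

For the perturbation (\ref{ustar}), the identity
$\det(\dot x_c,J\nabla\chi_j)=\dot x_c\cdot\nabla\chi_j$ gives
\[
M(s)={\rm Re}\,(e^{i\Omega s}I_c),\qquad
I_c=\int_\R e^{i\Omega t}\,\frac d{dt}(\chi_1+i\chi_2)(x_c(t))\,dt .
\]
Replacing $e^{i\Omega t}$ by $1$ makes an error $O(\Omega)=O(c)$. By
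(\ref{per}),
\[
I_c=(a_1+ia_2)\cdot(Q-P)+O(c).
\]
The vectors $a_1$ and $a_2$ are independent, so $I_c\neq0$ for small
$c>0$, and then $M$ has simple zeros. There are finitely many edges
modulo $\cL$. Fix $c$, and then $\varepsilon$, so that Melnikov's
theorem applies to all of them.

Let $P$ be a vertex whose horizontal edges are outgoing, and let
$q=P_\varepsilon$. Its eigenvalues are positive when $\varepsilon$ is
small. From $P$ one can take the steps $\pm e_1,\pm e_2,\pm e_1,\pm e_2$
along directed edges, with arbitrary signs. In particular one can
reach $P-k$ for each $k\in E$. By the inclination lemma, $W^u(q)$ has a
transverse intersection with $W^s(q-k)$. It remains to translate by
$k$. \qed

\medskip
From now on $c$ and $\varepsilon$ are fixed.

\subsection{Crossings.}
By the Hartman--Grobman theorem there are continuous coordinates
$(x,y)$ near $q$, defined on a neighborhood of $[-2,2]^2$, in which
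$F(x,y)=(\Lambda x,\Lambda^{-1}y)$ with $\Lambda>1$. We take the chart
so small that its $\cL$-translates are disjoint and lie in the interior
of $\tS$. Rectangles below refer to these coordinates, while ``$+k$''
always means Euclidean translation. The two axes are smooth arcs of
$W^u(q)$ and $W^s(q)$.

Iterate backwards the intersections given by Proposition \ref{mel}. For
each $k\in E$ we get a compact arc $\sigma_k\subset W^s(q)$ that lies
in $(-1,1)^2+k$ and has its endpoints on opposite sides of the
horizontal axis of that chart. Choose $b\in(0,1)$ smaller than $|y|$ at
all these endpoints, and put
\[
R=[-1,1]\times[-b,b].
\]
A {\it crossing} is a continuum, that is a compact connected set,
which lies in $R$ and meets both its top and its bottom. The crossings
form a compact set in the Hausdorff metric, and their diameters are
bounded below.

We shall use a standard property of continua. If a continuous function
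on a continuum takes the values $\alpha<\alpha'$, then some
subcontinuum is mapped onto $[\alpha,\alpha']$. In particular, a
continuum in $(-1,1)\times(-2,2)$ that meets both $\{y>b\}$ and
$\{y<-b\}$ contains a crossing.

\begin{lemma}\label{cover}
There are $N\geq1$ and $\delta_1>0$ with the following property. Let
$\Psi$ be a homeomorphism of $\tS$ with $|\Psi-F^{-N}|<\delta_1$ on
$R$. Then for each crossing $V$ and each $k\in E$ there is a
subcontinuum $V_k\subset V$ such that $\Psi(V_k)-k$ is a crossing.
\end{lemma}

\proof Choose $j$ so large that $F^j(\sigma_k)=\{0\}\times I_k$, with
closed intervals $I_k\subset(-b,b)$, for all $k\in E$. By continuity
there is $\eta>0$ such that $F^{-j}$ maps $[-\eta,\eta]\times I_k$ into
$((-1,1)\times(-2,2))+k$, with one horizontal side going into
$\{y>b\}+k$ and the other into $\{y<-b\}+k$. Take $l$ with
$\Lambda^{-l}<\eta$, and put $N=j+l$. The strip
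$H_k=[-1,1]\times\Lambda^{-l}I_k$ lies in $R$, and
$F^{-l}H_k=[-\Lambda^{-l},\Lambda^{-l}]\times I_k$.

Thus $F^{-N}$ maps $H_k$ and its two horizontal sides into the three
open sets just named. By compactness the same is true of $\Psi$ if
$\delta_1$ is small. A crossing $V$ has a subcontinuum in $H_k$ that
meets both horizontal sides of $H_k$. Its image under $\Psi$ contains
the translate by $k$ of a crossing. \qed

\medskip
Fix this $N$, and put $\lambda=1/(2NT)$. We take $\delta$ so small that
Proposition \ref{stab} applies, $t_{n+1}-t_n\leq2NT$, and
Lemma \ref{cover} applies to every map $\varphi_{t_{n+1},t_n}$. One
more smallness condition on $\delta$ appears in Lemma \ref{test}. In
the rest of the paper $u$ is a solution with bounded vorticity and
$d(u(0),u_*(0))<\delta$. Note that
\begin{equation}\label{nt}
n\geq\lambda t-1\quad\text{if }t\in[t_n,t_{n+1}).
\end{equation}

\begin{proposition}\label{branch}
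Let $0\leq m\leq n$, and let $V$ be a crossing. There are $4^{n-m}$
pairwise disjoint subcontinua $V_{\mathbf k}\subset V$, indexed by
$\mathbf k=(k_1,\dots,k_{n-m})\in E^{n-m}$, such that
\[
V'_{\mathbf k}=\varphi_{t_n,t_m}(V_{\mathbf k})-(k_1+\dots+k_{n-m})
\]
is a crossing, and
$\varphi_{t_n,t_{n-i}}(V_{\mathbf k})\subset R+k_1+\dots+k_i$ for
$0\le i\leq n-m$. The crossings $V'_{\mathbf k}$ are pairwise disjoint
as well.
\end{proposition}

\proof Apply Lemma \ref{cover} successively to
$\varphi_{t_n,t_{n-1}},\dots,\varphi_{t_{m+1},t_m}$, using that these
maps commute with $\cL$. At each step the four new subcontinua are
disjoint, because the sets $R+k$ are. For the last claim, $R$ projects
injectively to $\Sigma$, and $\varphi_{t_n,t_m}$ is a homeomorphism of
$\Sigma$. So the $V'_{\mathbf k}$ have disjoint projections. \qed

\subsection{Fences.}
A {\it picket of order $m$} is a set $\varphi_{t_m,0}(V)$, where $V$ is
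a crossing. It is a continuum that reaches far at time $0$ and is short
at time $t_m$.

Let $\gamma$ be a closed curve in $\Sigma$ with class
$w\in\cL\setminus\{0\}$, and let $\tg:\R\to\tS$ be a full lift of it.
Thus $\tg+w=\tg$.

\begin{lemma}\label{meet}
For all sufficiently large $m$, every picket of order $m$ meets $\tg$.
\end{lemma}

\proof The curve $\tg$ runs from one end to the other of a strip
parallel to $w$. It therefore separates the two half-planes outside
this strip. Choose $k\in E$ not parallel to $w$. By Proposition
\ref{branch}, a picket of order $m$ meets both $R+mk$ and $R-mk$. For
large $m$ these sets lie in different half-planes. \qed

\begin{lemma}\label{short}
For every $m$ there is a picket $Y$ of order $m$ such that the diameter
of $\varphi_{0,t}(Y)$ is bounded for $t\geq0$.
\end{lemma}

\proof Fix $k\in E$. Proposition \ref{branch} with the word
$(k,\dots,k)$ gives, for each $n\geq m$, a crossing $V^n$ such that
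$\varphi_{t_m,t_i}(V^n)\subset R-(i-m)k$ for $m\leq i\leq n$. A
Hausdorff limit $V$ of these crossings satisfies the same inclusion for
all $i\geq m$. Put $Y=\varphi_{t_m,0}(V)$. Since $u$ is bounded, the
diameter is bounded at the remaining times too. \qed

\medskip
We can now close the contour, as is done in \cite{DKK}.

\begin{proposition}\label{fence}
Let $X\subset\tS$ be bounded. There is a compact connected set $Z$
that separates $X$ from infinity in $\R^2$ and consists of two compact
pieces of lifts of $\gamma$ and two $\cL$-translates of a picket $Y$ as
in Lemma \ref{short}.
\end{proposition}

\proof Take linear coordinates $(r_1,r_2)$ in the plane with $w$ on the
positive $r_1$-axis, and let $X\subset\{|r_1|,|r_2|<B\}$. Choose lifts
$\tg_+\subset\{r_2>B\}$ and $\tg_-\subset\{r_2<-B\}$. By Lemmas
\ref{meet} and \ref{short} there is a picket $Y$ whose images have
bounded diameter and which meets both lifts. For a large integer $j$ we
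have $Y+jw\subset\{r_1>B\}$ and $Y-jw\subset\{r_1<-B\}$, and these
translates still meet both lifts. Let $Z$ consist of $Y\pm jw$ and of a
compact piece of each lift that joins them.

Every neighborhood of $Z$ contains a closed path made of four arcs that
lie, in cyclic order, in the four half-planes above. Such a path winds
once around each point of $X$. So every path from $X$ to infinity meets
$Z$. \qed

\section{Lower bounds.}\label{lb}

\subsection{An auxiliary statement.}
We shall measure both gradients and lengths on a family of arcs of
bounded length.

\begin{lemma}\label{test}
There are $L>0$, $r\in(0,1)$ and a compact set $K$ in the interior of
$\Sigma$, containing the projection of $R$, such that the following
holds if $\delta$ is small. For each $t\in[t_n,t_{n+1})$ there is a
smooth arc $S_t$ of length at most $L$ such that, whenever $|\zeta|<r$
and $m\leq n$, the arc $S_t+\zeta$ projects into $K$ and contains
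$4^{n-m}$ disjoint subarcs, each mapped by $\varphi_{t,t_m}$ onto an
$\cL$-translate of a crossing.
\end{lemma}

\proof Let $S$ be the smooth arc $\{0\}\times[-1,1]$ in the chart.
Every path uniformly close enough to $S$ contains a crossing. The arcs
$\varphi^*_{0,\tau}(S)$, $0\leq\tau\leq2NT$, have bounded length and
fill a compact subset of the interior of $\tS$. Put
$S_t=\varphi^*_{0,t-t_n}(S)$. By uniform continuity of $\varphi^*$ and
by (\ref{close}), the path $\varphi_{t,t_n}(S_t+\zeta)$ is as close to
$S$ as we wish if $r$ and $\delta$ are small. It then contains a
crossing, to which we apply Proposition \ref{branch}. A subcontinuum of
an arc is a subarc. For $K$ we take the projection of the union of $R$
and the closed $r$-neighborhood of all the arcs
$\varphi^*_{0,\tau}(S)$. \qed

\subsection{The vorticity gradient.}
{\it Proof of Theorem \ref{t1}.}
Let $A_m$ be the set of numbers $\alpha$ such that $\omega(t_m)$ equals
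$\alpha$ identically on some crossing. This set is compact, because the
set of crossings is. Since $\omega$ is $\cL$-periodic and is carried by
the flow, Proposition \ref{branch} gives $A_{m+1}\subset A_m$. There
are two cases.

Suppose that some $A_m$ is empty. By compactness there is $\eta>0$ such
that the oscillation of $\omega(t_m)$ on every crossing is at least
$\eta$. Let $t\in[t_n,t_{n+1})$ with $n\geq m$. The oscillation of
$\omega(t)$ on each subarc given by Lemma \ref{test} is then at least
$\eta$, so
\[
\int_{S_t+\zeta}|\nabla\omega(t)|\,ds\geq\eta\,4^{n-m},\qquad|\zeta|<r .
\]
Integrating over $\zeta$ and changing the order of integration, we
obtain
\[
L\,\|\nabla\omega(t)\|_{L^1(K)}\geq\pi r^2\eta\,4^{n-m}.
\]
In view of (\ref{nt}) and $4>e$, this implies (\ref{grow}).

Suppose instead that no $A_m$ is empty. Then some $\alpha$ belongs to
all of them, and the lift of the level set $\{\omega(0)=\alpha\}$
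contains pickets of every order. By Lemma \ref{meet}, this level set
meets every closed curve that is not contractible in $\T$. By
Proposition \ref{branch} and periodicity, its lift contains $4^m$
disjoint crossings for every $m$. The length of a continuum is at least
its diameter, so the level set has infinite length in $K$. \qed

\begin{remark}
In the first case one of the subarcs has length at most $L4^{m-n}$.
Hence every H\"older norm of $\omega(t)$ with a positive exponent also
grows exponentially.
\end{remark}

\subsection{The length of a material curve.}
{\it Proof of Theorem \ref{t2}(a).}
By Lemma \ref{meet} there is $m$ such that $\varphi_{0,t_m}(\gamma)$
meets the projection of every crossing. Let $\gamma^u$ be the
projection of the smooth arc $[-\frac32,\frac32]\times\{0\}$. A path
close to this arc stays in $\{|y|<b\}$ and goes from $\{x<-1\}$ to
$\{x>1\}$, so it meets every crossing. Such paths therefore have the
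same property with $m=0$, and we treat both cases together.

Let $t\in[t_n,t_{n+1})$ with $n\geq m$. We may assume that the curve at
time $t$ has finite length $\ell$. Let $\Gamma(s)$ and $S_t(s')$ be the
parametrizations of this curve and of $S_t$ by arc length. By Lemma
\ref{test}, the map
\[
(s,s')\mapsto\Gamma(s)-S_t(s')\in\T
\]
takes each value $\zeta$ with $|\zeta|<r$ at least $4^{n-m}$ times. It
is Lipschitz, and its Jacobian is at most $1$ in absolute value. The
area formula gives $\ell L\geq\pi r^24^{n-m}$, and the claim follows
from (\ref{nt}). \qed

\section{Dispersion.}\label{dis}

{\it Proof of Theorem \ref{t2}(b).}
Take $m$ as in Lemma \ref{meet}. Let $n\geq m$, $\mathbf k\in E^{n-m}$
and $\kappa=k_1+\dots+k_{n-m}$. Apply Proposition \ref{branch} to any
crossing $V$. The crossing $V'_{\mathbf k}$ meets
$\varphi_{0,t_m}(\gamma_0)+e$ for some $e\in\cL$. Since $R$ and
$\varphi_{0,t_m}(\gamma_0)$ are bounded, $|e|$ is bounded independently
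of $n$ and $\mathbf k$. Translating by $\kappa$ and flowing to time
$t_n$, we find that $\varphi_{0,t_n}(\gamma_0)+e+\kappa$ meets
$V\subset R$. Thus $\varphi_{0,t_n}(\gamma_0)$ comes within a bounded
distance of $-\kappa$.

Every point of the square $\{|x_1|+|x_2|\leq2(n-m)\}$ is within a
bounded distance of such a point $-\kappa$. By (\ref{nt}), this square
contains the disc of radius $\lambda t$ when $t\in[t_n,t_{n+1})$ is
large. Between the times $t_n$ and $t$ particles move a bounded
distance. \qed

\medskip
{\it Proof of Theorem \ref{t2}(c).}
Let $Z$ be the fence given by Proposition \ref{fence}. The map
$\varphi_{0,t}$ preserves the boundary of each obstacle, so it extends
to a homeomorphism of $\R^2$. Therefore $\varphi_{0,t}(Z)$ separates
$\varphi_{0,t}(X)$ from infinity, and $\varphi_{0,t}(X)$ lies in the
convex hull of $\varphi_{0,t}(Z)$.

The images of the two pieces of lifts of $\gamma$ are covered by a
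fixed finite family of $\cL$-translates of $\varphi_{0,t}(\gamma_0)$.
The images of the two pickets meet these sets and have bounded
diameter. Hence $\varphi_{0,t}(Z)$ is within a bounded distance of
$\varphi_{0,t}(\gamma_0)$, and the result follows. \qed

\begin{remark}\label{r2}
Both theorems remain true if the four obstacles in $\T$ are
independently perturbed by a small amount in $C^\infty$. Indeed, the
construction (\ref{ustar}) and Proposition \ref{stab} use no symmetry.
The field $v_c$, the space $\cH$ and the number $\beta$ depend
continuously on the obstacles. So, with the same $c$ and $\varepsilon$,
the new reference flow is close to the old one on the compact set of
interior orbits used in Lemmas \ref{cover} and \ref{test}. These lemmas
need only $C^0$ closeness, and the rest of the proof is unchanged.
\end{remark}

\end{document}
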